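# Universal purification dynamics of local monitored Clifford circuits at finite measurement rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** When every measurement is preceded by a global random Clifford unitary, the entropy of a monitored system follows a solvable death process. Magni, Gerbino, Turkeshi and De Luca derived this law and found numerically that local circuits obey it too. We prove it for the nearest-neighbor brick-wall circuit on a ring of $L$ qudits, for every prime dimension $q$ and every sufficiently small fixed measurement rate $p>0$. There is a time $T_P$, exponential in $L$, such that the entropy at times $xT_P$ converges to the death process, in law and with all its moments. The proof uses neither replicas nor a large local dimension. It combines a Peierls bound for Pauli domain walls, a gluing law for long circuits, and a bound that excludes avalanches of purification events.

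***Introduction.***—A weakly monitored circuit hides quantum information from its own measurements [1]. Started from the maximally mixed state, it is expected to stay mixed for a time $T_P$ exponential in the system size [2,3]. Replica arguments predict that the dynamics on this scale forgets the microscopic model [4,5].

For Clifford circuits, Magni *et al.* [6] identified the scaling limit. In a model that alternates a *global* random Clifford unitary with one measurement, the entropy is a Markov chain. It converges to the pure-death process $R(x)$, started from infinity, with rates
$$\gamma_r=q^r-q^{-r}\qquad (r\to r-1).\tag{1}$$
Magni and Turkeshi [7] have since solved the global model for any replica number and for the real and quaternionic Clifford groups. Related limit theorems hold for products of dense random matrices over finite fields [8]. None of these results involves spatial locality. For brick-wall circuits, the evidence in Ref. [6] is a data collapse with $L\le14$ and a fitted $T_P$.

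Locality raises three difficulties. The entropy is no longer Markovian. The state is never uniformly scrambled, because measurements interrupt the gates at a finite rate. Finally, rare configurations can remove many logical qudits at once, and if they occurred at rate $1/T_P$ they would change the limit. We know of no earlier proof even that $T_P$ is exponential in this circuit.

This Letter overcomes these difficulties at small fixed $p$. Our first step turns the domain-wall picture of Ref. [9] into a bound. Its closest rigorous precedent is the self-avoiding-walk estimate of McGinley, Ho and Malz for shallow circuits and random tensor networks [10]. We also borrow the use of large random tensors from Ref. [11]. The limit argument is modeled on the Möhle–Sagitov criterion, by which a genealogy converges to Kingman's coalescent when multiple mergers are negligible [12]. The three estimates stated below are proved in the End Matter and the Supplemental Material.

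***Stabilizer codes and Pauli flows.***—Pauli strings modulo phases are vectors of the symplectic space $\mathbb F_q^{2L}$. A mixed stabilizer state is specified, up to phases, by an isotropic subspace $W$ of dimension $L-r$. We call $W$ a *code of rank $r$*. All its Rényi entropies equal $r$ in units of $\log q$, and its logical operators form $W^\perp/W$. Measurement outcomes affect only phases, so Born averages reduce to averages over circuits. A *drop* is a decrease of $r$ by one.

View a circuit as a graph whose vertices are gates and whose edges are worldline segments. A *flow*, or Pauli web [13], assigns a vector of $\mathbb F_q^2$ to each leg of each gate, subject to three rules. Each gate maps its inputs to its outputs. The two ends of an unmeasured edge agree. The two ends of a measured edge are arbitrary multiples of $Z$. A gate is *active* if the flow is nonzero on it. We use three standard facts.

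(i) The boundary values of the flows of any network form a Lagrangian subspace, namely the stabilizer group of that tensor network. Restrict the initial and final values to $W^\perp$ and $W'^\perp$, for codes of total rank $\rho$. Remove some gates, and set some of the exposed legs to zero. The values on the other $n$ exposed legs then span at most $n+\rho$ dimensions, since they are isotropic on a subspace of codimension at most $\rho$.

(ii) Call a class of $W^\perp/W$ *dead* at time $t$ if it is the initial value of a flow that vanishes after layer $t$. The number of drops up to time $t$ is the dimension of the space of dead classes. A flow may be *truncated* to the active gates connected to the initial boundary. This gives a flow with the same initial value.

(iii) The *rank of a circuit* is the entanglement between its input and output, which equals the entropy it leaves in the maximally mixed state. It is invariant under time reversal and cannot increase under concatenation. If circuits of ranks $r\le s$ are joined through a uniform global Clifford, the result has rank $r$ except with probability $q^{r-s}$. Indeed, each of fewer than $q^{L+r}$ logical strings is measured with probability at most $q^{-L-s}$.

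***The brick-wall model.***—Take a ring of $L$ qudits, with $L$ even. Layers of independent uniform two-qudit Cliffords act alternately on even and odd bonds. After each layer, every qudit is measured in the $Z$ basis with probability $p$. Let $S_t$ be the entropy after $t$ layers, starting from the maximally mixed state. Positive constants $c,C$ are independent of $L$ and may change from line to line.

**Theorem.** *For every prime $q$ there is $p_0>0$ with the following property. For each fixed $0<p\le p_0$ there are times $T_P(L)$, with $e^{cL}\le T_P\le Cq^{3L}$, such that*
$$\big(S_{\lfloor xT_P\rfloor}\big)_{x>0}\;\longrightarrow\;\big(R(x)\big)_{x>0}\qquad(L\to\infty)$$
*in finite-dimensional distributions. For each $x>0$, all moments of the entropy and of the purity converge.*

It is convenient to start instead from a uniformly random code of even rank $r_0$. If $r_t$ is its rank at time $t$, fact (iii) gives
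$$\Pr\big[\min(r_t,r_0/2)\ne\min(S_t,r_0/2)\big]\le q^{-r_0/2}.\tag{2}$$
When $S_t>r_0/2$, one first lowers the rank of the circuit to $r_0/2$ by appending logical measurements.

***Three estimates.***—Throughout, $p$ is small and $L$ is large. Set $\theta=0.99$ and $\zeta=CL^2\theta^{L/2}$.

**Proposition 1 (drop rates).** *(a) From any code of rank $r$, layer $t\ge L$ contains a drop with probability at most $q^r\zeta$. For a uniformly random code this holds for all $t\ge1$. (b) From any code of rank $r\ge1$, a drop occurs within $2\lceil p^{-1/2}\rceil$ layers with probability at least $q^{-3L}$.*

Let $\delta(W)$ be the probability of a drop in the first $2L$ layers from $W$. By part (a), its mean is at most $2Lq^r\zeta$ once the code has evolved for $L$ layers, and at all times if the initial code is uniformly random.

Next consider a uniformly random stabilizer state on $r+s$ qudits. Let $\Delta_{r,s}$ be the number of independent stabilizers supported on the first $r$ qudits. Take an even $\ell\sim(\ln L)^{1/4}$, and set $r_*=2\lfloor c_1\ell\rfloor$ and $\eta=q^{-r_*/2}$, with $c_1>0$ a small constant.

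**Proposition 2 (gluing).** *There is an even $n_0=O(L)$ such that, for every code $W$ of rank $r$ and every even $\tau$, the number of drops in $n_0+\tau$ layers has the law of $\Delta_{r,S_\tau}$, up to total variation $\delta(W)+Cq^r\eta$.*

Thus the circuit remembers only the rank of a well-protected code. Counting vectors and commuting pairs gives
$$\mathbb E[q^\Delta-1]=\frac{q^{2r}-1}{q^{r+s}+1},\qquad 
\mathbb E[(q^\Delta-1)(q^\Delta-q)]=\frac{(q^{2r}-1)(q^{2r-1}-q)}{(q^{r+s}+1)(q^{r+s-1}+1)}\le q^{2r-2s}.$$
Hence $\Pr[\Delta\ge1]\le q^{r-s}$, and
$$\Pr[\Delta=1]=\frac{\gamma_r\,q^{-s}}{q-1}+O(q^{2r-2s}),\qquad \Pr[\Delta\ge2]=O(q^{2r-2s}).\tag{3}$$
This is the origin of the rates (1). The last estimate will control the error terms in Eq. (3).

**Proposition 3 (no avalanches).** *Start from a uniformly random code of rank $r$. For every $t$, the probability that the first drop is in layer $t$ and that five drops occur by layer $t+L$ is at most $CL^Cq^{5r-4L}$.*

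***Scaling limit: the death process.***—We now prove the Theorem. Write $m_j(\tau)=\mathbb E[q^{-jS_\tau}]$.

We first fix the timescale. Equation (2) with $r_0=r_*$ and Proposition 1(a) give
$$m_1(\tau+2)-m_1(\tau)\le C\eta,\qquad m_1(\tau)\le\tau q^{r_*}\zeta+C\eta .$$
Since $p>0$, $m_1(\tau)\to1$ as $\tau\to\infty$. Let $\tau$ be the first even time with $m_1(\tau)\ge\sqrt\eta$, and evaluate $m_1,m_2$ at this time from now on. Then $m_1\sim\sqrt\eta\to0$ and $\tau\ge e^{cL}$. Define
$$T_P=(q-1)\,\frac{\tau+n_0}{m_1}.\tag{4}$$
By Proposition 2, a code of rank $r$ drops within $\tau+n_0$ layers with probability at most
$$\delta(W)+Cq^rm_1.\tag{5}$$
Comparing this with Proposition 1(b) for a random code of rank one gives $\tau q^{-3L}\le Cm_1$. Both bounds on $T_P$ follow.

We next show that $m_2\ll m_1$. Let $K\le\log_q(1/m_1)$, and start from a random code of rank $K+5$. If $S_\tau\le K$, this code suffers at least five drops by time $\tau$. There are two cases.

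* Five drops occur within $L$ layers of the first. By Proposition 3 and $\tau\le Cq^{3L}$, this has probability at most $q^{-L/2}$.
* Some drop comes more than $L$ layers after the first. Apply Eq. (5) at time zero, and again $L$ layers after the first drop. The mean of $\delta$ is exponentially small at both times, so the probability is at most $C(q^Km_1)^2$.

Therefore $\Pr[S_\tau\le K]\le Cq^{2K}m_1^2$. With $K_0=\lfloor\log_q(1/m_1)\rfloor$,
$$m_2\le\sum_{K\le K_0}q^{-2K}\Pr[S_\tau\le K]+q^{-K_0}m_1\le Cm_1^2\ln(1/m_1)\le m_1^{3/2}.$$

Now observe a random code of fixed rank $r_0$ every $\tau+n_0$ layers. Conditionally on the entire past, Proposition 2 and Eq. (3) give
$$\Pr[r\to r-1]=\frac{\gamma_rm_1}{q-1}+O(e_r),\qquad\Pr[r\to r'\le r-2]=O(e_r),\tag{6}$$
where $e_r=q^{2r}m_1^{3/2}+\delta(W)$ and $W$ is the current code. Reaching time $xT_P$ takes $O(1/m_1)$ steps, so the expected total error vanishes. The observed ranks therefore converge to the death process started at $r_0$. Monotonicity extends this to the times $\lfloor xT_P\rfloor$. Since $\sum_r\gamma_r^{-1}<\infty$, that process converges to $R(x)$ as $r_0\to\infty$. Equation (2) then yields the convergence of $S_{\lfloor xT_P\rfloor}$.

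***Universal entropy and purity.***—The purity is bounded, so its moments converge. For the entropy we need a tail bound. If $S_t>j$, a random code of rank $j$ survives intact with probability at least $1/2$, by fact (iii). For $1\le j\le j_1=\lfloor\frac14\log_q(1/m_1)\rfloor$, Eq. (6) gives this code a drop probability of at least $cq^jm_1-\delta(W)$ per step. Thus
$$\Pr[S_{\lfloor xT_P\rfloor}>j]\le2e^{-cxq^j}+e^{-cL}.$$
At $j=j_1$ this is smaller than any power of $1/L$, because $q^{j_1}\gg(\ln L)^2$. Since $S_t\le L$, every power of the entropy is uniformly integrable. This completes the proof of the Theorem. ∎

The entropy, purity and variance curves computed in Ref. [6] are therefore exact for the local circuit as $L\to\infty$. This includes the $O(1)$ variance and the log-periodic modulation that appear when $x\to0$ afterwards. The curve $\mathbb E[R(x)]$ is continuous and strictly decreasing. Hence the crossing prescription used there to extract $T_P$ agrees asymptotically with Eq. (4).

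***Discussion and outlook.***—The death process is the scaling limit of a circuit with two-site gates, fixed local dimension and a positive density of measurements. Global scrambling is not needed. The proof uses only rare local configurations that act as random tensors, together with the stiffness of domain walls.

The result has limits. The threshold $p_0$ produced by Proposition 3 is very small, and we have not evaluated it. We do not claim the value $p=0.06$, the open boundaries, or the single-site protocols simulated in Ref. [6]. The exponent of $T_P$ is bounded but not determined. Extending the Theorem to the whole volume-law phase, to higher dimensions, and to the symmetry classes of Ref. [7] remains open.

## End Matter

***A. Peierls bound.***—The gates form a tilted square lattice on a cylinder. A *wall* of a flow is a self-avoiding dual path such that every edge it crosses has an active gate on the left and an inactive gate on the right. Its *size* is the larger of its extents in space and time, measured in the universal cover.

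**Lemma 1.** *Impose boundary conditions of total rank $\rho$, as in fact (i). Let $Q_1,\dots,Q_j$ be regions at mutual distance at least ten. For small $p$, the probability that some flow has a wall of size at least $d$ in every $Q_i$ is at most*
$$q^\rho\prod_i C|Q_i|\,\theta^d .$$
*Measurements may be switched off on any set of edges. The network outside the regions may be arbitrary, provided it is independent of the randomness inside them.*

*Proof.* Take one region first. Keep only the part of the wall between its two extreme points in the direction of larger extent. This part extends by two opposite rays to a simple curve, so its net turning is at most $2\pi$ in absolute value.

Fix such a path, crossing $n$ edges. It makes $n_s$ straight moves and $n_t$ turns, with $n_s+n_t=n-1$. Let $G$ be the set of gates on its left. A left turn introduces no new gate of $G$, and the numbers of left and right turns differ by $O(1)$. Hence $|G|\le n_s+n_t/2+C$.

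At a straight move, the two crossed edges are parallel, and their left endpoints are joined by a *side edge*. Let $\mu$ count the measured edges among the crossed and side edges. Unmeasured crossed edges carry zero.

Suppose the three edges of a straight move are unmeasured. One of its two active gates has the side edge and a zero edge as its two outputs, or as its two inputs. The side edge is therefore nonzero. A side edge serves at most two moves, so this forces $A\ge n_s/2-\mu$ distinct edges to be nonzero.

Condition on the measurement locations and on all gates outside $G$. Each forced edge has $q^2-1$ possible values. Applying fact (i) to the other legs, the number of candidate values on the legs of $G$ is at most
$$q^{\rho+4|G|-(n-\mu)-2A}(q^2-1)^A .$$
A candidate that is nonzero on every gate of $G$ satisfies these gates with probability at most $(q^4-1)^{-|G|}$. The wall thus has probability at most
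$$C^{1+\mu}q^{\rho-n}u^{n_s}v^{n_t},\qquad u=\frac{(1-q^{-2})^{1/2}}{1-q^{-4}},\quad v=(1-q^{-4})^{-1/2}.$$

At each dual vertex, exactly one of the two turns reverses the time direction of the path. A left reversal crosses both outputs, or both inputs, of an active gate, so one of these edges is measured. Distinct left reversals use distinct edges. The bound on the net turning makes the numbers of left and right reversals equal up to $O(1)$. There are thus at most $2\mu+C$ reversals.

We may therefore give each reversal a factor $1/100$, at the price of enlarging the constant in $C^{1+\mu}$. Averaging over the measurement locations and summing over paths with a given first edge gives
$$Cq^\rho\Big[\frac{u+v+v/100}{q}\,(1+Cp)^2\Big]^n.$$
For $q=2$ we have $u<0.924$ and $v<1.033$, so the fraction is below $0.984$. For $q\ge3$ it is below $0.7$. The bracket is thus at most $\theta$ for small $p$. Now sum over $n\ge d$ and over the first edge.

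For several regions, remove all the sets $G$ simultaneously. The count and the probabilities factorize, with a single factor $q^\rho$. ∎

To find walls we use planar duality. If $X$ is a connected set of vertices of a planar graph and $Y$ is a component of its complement, the edges between $X$ and $Y$ form a self-avoiding dual cycle.

***B. Drop rates.***—We prove Proposition 1.

(a) Suppose layer $t$ contains a drop. Take a class that is dead at $t$ but not at $t-1$, and a flow representing it that vanishes after layer $t$. Add an auxiliary vertex joined to all gates of layer $1$, and another joined to all gates of layer $t+1$.

Let $X$ consist of the first auxiliary vertex and the active gates connected to it. Let $Y$ be the component of the complement containing the second. By truncation, $X$ reaches layer $t$. The dual cycle therefore crosses an edge between layers $t$ and $t+1$, and it winds around the ring. Following it from that edge gives a wall of size $L/2$ in the last $L$ layers. Lemma 1 bounds the probability by $q^r\zeta$.

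A uniformly random code is the limit of a fixed code evolved through $n\to\infty$ unmeasured layers, because the gates generate $\mathrm{Sp}(2L,q)$. The bound is uniform in $n$, which proves the second statement.

(b) Put $d=\lceil p^{-1/2}\rceil$ and fix a nontrivial logical string. Cut the ring into intervals of even lengths between $2d$ and $4d$, aligned with the first layer. In each interval, require the two outermost gates to output zero on their outer legs. Each does so with probability at least $1/(q^2+1)$, whatever its input, and the interval shrinks by two sites.

Repeat until one gate remains. Require it to output a multiple of $Z$ on one site and zero on the other, which has probability at least $(q^2+1)^{-2}$. Require that site to be measured, and forbid all other measurements for $2d$ layers. The string is then dead. The total probability is at least
$$(q^2+1)^{-L}\,p^{L/2d}\,(1-p)^{2dL},$$
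which exceeds $q^{-3L}$ for small $p$. ∎

***C. Gluing.***—We prove Proposition 2. We may assume $r\le r_*/2$, since otherwise the bound is trivial.

*A random tensor in the circuit.* By the normal form of bipartite stabilizer states [14], every Lagrangian relation on $\ell$ qudits is a Clifford, followed by $Z$ measurements on some sites and a second Clifford. By Gaussian elimination it can be realized in $h=O(\ell^2)$ layers on $\ell$ adjacent sites, with trivial gates across the two sides. Any prescribed configuration of this rectangle has probability at least $\pi=e^{-C\ell^3}$. We include in the rectangle the measurement rounds just before and after it.

Set $n_0=6L+h$, with $h$ even. In the middle $h$ layers there are $J\sim L/(\ell+2)$ disjoint rectangles. Choose one uniformly and resample it so that it implements a uniformly random Lagrangian relation. Call it the *patch*. The density of the new circuit law relative to the old is an average of $J$ independent variables of mean one, each bounded by $1/\pi$. The two laws are thus within total variation $(J\pi)^{-1/2}\ll\eta$.

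*Compressing the future.* After the last $\tau$ layers, append a uniform global Clifford and measure all but $r_*$ qudits. By fact (iii), this changes the final rank with probability at most $q^{r-r_*}$.

Read backwards, this compressed future is a random code of rank $r_*$ evolved for $\tau$ layers. It defines a code $W'$ of rank $s'\le r_*$ at time $n_0$. By Proposition 1(a), the reversed evolution of $W'$ has a drop in the next $2L$ layers with probability at most $2Lq^{r_*}\zeta$.

Let $E=W^\perp/W$ and $E'=W'^\perp/W'$. The first $n_0$ layers define a Lagrangian subspace $\Lambda\subset E\oplus E'$. The number of drops in the compressed circuit is $\dim(\Lambda\cap E)$.

*Logical flows cannot avoid the patch.* Remove the patch. Suppose a flow vanishes on its legs and has a nonzero class in $E$. Unless $W$ drops in the first $2L$ layers, the cluster $X$ of Sec. B extends beyond layer $2L$. Also, the gates of layer $3L$ whose two outputs enter the patch are inactive.

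Apply planar duality to the first $3L$ layers, with the second auxiliary vertex placed after layer $3L$. The resulting cycle crosses the worldline of the central site of the patch, at some depth $z\ge1$ below the patch.

* If $z\le L$, following the cycle from there gives a wall of size $\max(z/2,\ell/4)$ before any auxiliary edge is reached.
* If $z>L$, the cycle passes through time $2L$, and it contains a wall of size $L/2$.

Lemma 1, summed over $z$, bounds the probability by
$$Cq^{r+r_*}\big(\ell^3\theta^{\ell/4}+L^2\theta^{L/2}\big)\le Cq^r\eta,$$
provided $c_1$ is small. The same argument in reversed time treats flows with a nonzero class in $E'$.

*Uniformity.* Outside these events, no nontrivial stabilizer of the punctured network is supported on $E\oplus E'$ alone. Hence $E\oplus E'$ is maximally entangled with the legs of the patch. Any Clifford on $E\oplus E'$ can then be moved to those legs, where the uniform patch absorbs it. The law of $\Lambda$ is therefore invariant under the symplectic group, so it is uniform. The number of drops has the law of $\Delta_{r,s'}$.

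Finally, by the time reverse of Eq. (2), we have $\min(s',r_*/2)=\min(S_\tau,r_*/2)$ except with probability $\eta$. For $s\ge r_*/2$, $\Delta_{r,s}=0$ except with probability $q^r\eta$. We may thus replace $s'$ by $S_\tau$. ∎

## Supplemental Material

We prove Proposition 3. Put $k=5$. The idea is that each of $k$ independent dying flows must cross a thin, almost unitary region that transports about $L$ qudits. Each crossing costs a factor close to $q^{-L}$. To make these costs multiply, we use random tensors of fixed size inside the circuit.

In this section $c,C$ depend only on $q$. We choose, in this order, a small $\varepsilon$, a large integer $M$, a large even integer $w$, a large multiple $a$ of $w$, and a small $p$. All are independent of $L$.

As in Sec. B, replace the random initial code by a fixed code $W$ followed by arbitrarily many unmeasured layers. On the event in question there is a space $F=\operatorname{span}(f_1,\dots,f_k)$ of flows with the following properties. Their initial values lie in $W^\perp$ and they vanish after layer $t+L$. Every nonzero $f\in F$ has a class that is not dead before layer $t$.

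***S1. Screening.***—A *slot* consists of $w$ adjacent sites over $h$ layers, where $h$ now depends only on $w$ and $q$. For large $h$, every element of $\mathrm{Sp}(2w,q)$ can be realized in a slot with trivial gates across its sides. We can therefore *mark* disjoint slots independently, with some probability $\pi>0$, so that a marked slot acts as a uniform element of $\mathrm{Sp}(2w,q)$. The marks are coupled to the gates and are independent of the measurement locations.

Tile spacetime by *cells* of width between $a$ and $2a$ and of common height between $10a$ and $11a$. The *window* of a cell is its row of input legs. At height $10a$, strictly inside each cell, place a row of at least $a/2w$ disjoint slots. The leftmost marked one is the cell's *patch*. A flow *misses* a cell if it is nonzero on the window, but the cell has no patch or the flow vanishes on the input of the patch.

Group cells into *boxes* with $B=Ma/w$ rows and between $B$ and $2B$ columns. Put $b=Ba$, so that $B^2w=Mb$. A box is *screening* if, with its measurements deleted, every flow inside it misses at most $\varepsilon^2B^2$ cells. Here the boundary values of the flow are arbitrary.

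**Lemma 2.** *Boxes are screening independently, each with probability at least $1-e^{-b}$.*

*Proof.* We use the operator-spreading walk of Ref. [15] in dual form. Given its input, a gate outputs zero on a specified leg with probability
$$\sigma+(1-\sigma)\,\mathbf 1[\text{input}=0],\qquad\sigma=\frac1{q^2+1}.$$
Hence the probability that a flow vanishes on an interval equals the probability that it vanishes, at an earlier time, on a random interval. The endpoints of this interval step outward with probability $1-\sigma\ge4/5$ and inward with probability $\sigma$. They annihilate on meeting.

Starting from length $w$, annihilation has probability at most $q^{-2w}$, by gambler's ruin. Otherwise the interval covers the window after $10a$ steps, except with probability $2e^{-ca}$. Given the past, a cell is thus missed with probability at most
$$q^{-2w}+2e^{-ca}+(1-\pi)^{a/2w}\le q^{-w}.$$

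Fix the incoming boundary values of the box. There are at most $q^{Cb}$ choices, and they determine the flow. Discard the $30B\le\varepsilon^2B^2/2$ cells nearest the lateral sides. Among the others, cells that are 25 columns apart in one row have disjoint light cones. Exposing the rows in order, any prescribed $j$ cells are all missed with probability at most $q^{-wj/25}$.

The box therefore fails to be screening with probability at most
$$q^{Cb}\,2^{2B^2}q^{-w\varepsilon^2B^2/50}.$$
Since $B^2w=Mb$, this is below $e^{-b}$ for $M\ge C/\varepsilon^2$ and $w\ge M$. ∎

***S2. Good boxes.***—Two boxes *touch* if they share a side or a corner. Let $Q^+$ be the union of the boxes within distance 20 of a box $Q$. A pair of adjacent cells *disagrees* for $f$ if $f$ vanishes on exactly one of the two windows. Call $Q$ *bad* if any of the following holds:

(a) there is a measurement within distance 21 boxes of $Q$;

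(b) $Q$ is not screening;

(c) for some $f\in F$, at least $\varepsilon B$ pairs in $Q^+$ disagree.

Let $Q$ be good and $f\in F$. By the isoperimetric inequality for the grid, $f$ is either zero on all but $C\varepsilon^2B^2$ windows of $Q^+$, or nonzero on all but that many.

In the first case, $f$ vanishes identically on $Q$ and on the boxes touching it. Otherwise unitarity and the light cone would give a nonzero window in each of $B$ rows of $Q^+$. Most of these rows also contain a zero window, so (c) would hold.

Define the *kernel* $K(Q)=\{f\in F:\ f\equiv0\text{ on }Q\}$. The dichotomy shows that touching good boxes have the same kernel. Since $Q$ is screening and $|F|=q^k$, it also shows that all but $C\varepsilon^2B^2$ cells of $Q$ are *faithful*. This means that the cell has a patch, and that the elements of $F$ vanishing on this patch are exactly those of $K(Q)$.

***S3. Bad clusters are small.***—Consider a disagreeing pair with no measurement nearby. At the time of the zero window, $f$ has a gap of length at least $a$. By the light cone, this gap has an endpoint within distance $Ca$. A gap shrinks by at most two sites per layer. Following the endpoint for $a/4$ layers thus gives a wall of size $a/5$, in a region of area $Ca^2$.

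Fix $j$ boxes and suppose that all are bad. Then $cj$ well-separated boxes among them are all of type (a), all of type (b), or all of type (c) but not (a) for one and the same $f$.

The first case has probability at most $(Cpb^2)^{cj}$, and the second at most $e^{-cbj}$. In the third, each box contains $c\varepsilon B$ well-separated disagreeing pairs. Lemma 1, with a union bound over their positions, gives at most
$$q^r\big(CB^2a^2\theta^{a/5}\big)^{c\varepsilon Bj}\le q^re^{-c\varepsilon bj}.$$
The choice of the subfamily costs at most $2^j$. There are at most $C^j$ connected sets of $j$ boxes through a given box. Both factors are absorbed because $\varepsilon b$ is large.

Hence, except with probability $CL^Cq^{r-kL}$, every cluster of touching bad boxes that meets the time range $[t-L^2,t+L^2]$ has at most
$$j_0=\frac{CL}{\varepsilon b}$$
boxes, for every admissible $F$.

Such a cluster has area at most $CLb/\varepsilon$. The probability that some connected set of at most $j_0$ boxes meeting this range contains $\varepsilon L$ measurements is at most
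$$L^C\,C^{j_0}\,(Cpb/\varepsilon^2)^{\varepsilon L}.$$
For small $p$ this is below $L^Cq^{-kL}$. We discard both exceptional events.

***S4. Choice of the cuts.***—The clusters have height $O(L)$. By planar duality, there is a winding loop of good boxes in the time range $(t-L^2,t)$, and another in $(t+L,t+L^2)$. The later loop has kernel $F$. The earlier loop has kernel zero: a nonzero $f$ vanishing on it could be truncated there, so its class would be dead before layer $t$.

We use the following boundary-connectivity fact [16]. In each component of the complement of a cluster, the boxes touching the cluster form a connected set. These boxes are good, so they share one kernel. Between the two loops, the kernel can therefore change only across winding clusters, and these are ordered in time.

Call a good box *$i$-dead* if $K(Q)$ contains an element of $f_i+\operatorname{span}(f_1,\dots,f_{i-1})$, and *$i$-alive* otherwise. A box is $i$-alive for exactly $k-\dim K(Q)$ indices $i$. The earlier loop is $i$-alive and the later loop is $i$-dead. For each $i$, there is thus a winding cluster $\mathcal C_i$ that is $i$-alive on its past side and $i$-dead on its future side.

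Let $\mathcal B$ be the set of good boxes touching some $\mathcal C_i$. Let $\mathcal Y$ be the set of patches of their faithful cells. Then
$$|\mathcal Y|\le Cj_0B^2=\frac{CML}{\varepsilon w}\le\varepsilon L$$
for large $w$.

For $Q\in\mathcal B$, let $N_Q$ be the space of flows inside $Q$ that vanish on its patches in $\mathcal Y$. This space does not depend on the Cliffords in those patches. Since $Q$ is screening, each element of $N_Q$ is nonzero on at most $C\varepsilon^2B^2$ windows. By the light cone, it is nonzero on at most $C\varepsilon^2B^2$ cells, counting the cells near the lateral sides.

Call a cell *exceptional* if some element of $N_Q$ is nonzero on it. A uniform element of $N_Q$ is nonzero on each exceptional cell with probability at least $1/2$. Hence $Q$ has at most $C\varepsilon^2B^2$ exceptional cells.

Let $\Sigma_i$ be $\mathcal C_i$ thickened by $s$ cells, where $1\le s\le B/4$. Let $\partial\Sigma$ be the union of the edge boundaries of the $\Sigma_i$. These edges lie in $\mathcal B$, and we assign each to the cell of its outer endpoint. A given cell meets $\partial\Sigma$ for only $O(1)$ values of $s$. For some $s$, the number of *exceptional edges* in $\partial\Sigma$ is therefore at most
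$$C\varepsilon^2bj_0\le C\varepsilon L.\tag{S1}$$

Let $\mathcal D_i$ be the $i$-dead part of the boundary of $\Sigma_i$. Suppose that, forward in time, $n_{\rm in}$ of its edges enter $\Sigma_i$ and $n_{\rm out}$ leave it. Each worldline first enters $\Sigma_i$ from an $i$-alive box and last leaves it into an $i$-dead box. Each intermediate excursion outside $\Sigma_i$ has the same kernel at both ends. Therefore
$$n_{\rm out}-n_{\rm in}=L.\tag{S2}$$

***S5. Counting.***—Fix the clusters $\mathcal C_i$, the kernels in $\mathcal B$, the cells of $\mathcal Y$, and $s$. There are at most $CL^Ce^{C\varepsilon L}$ choices. Condition on the measurement locations, the marks, and all gates except those inside the patches of $\mathcal Y$. These patches are now independent uniform Cliffords. The bound (S1) and the bound on measurements depend only on the conditioned variables, so we may assume both.

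Remove the patches of $\mathcal Y$. We count the candidate values of $f_1,\dots,f_k$ on their legs and on $\partial\Sigma$, one flow at a time. Given these values for $f_1,\dots,f_{i-1}$, the kernels determine those of $f_i$ in all $i$-dead boxes. Two candidates for $f_i$ thus differ by a flow of the punctured circuit that vanishes on $\mathcal D_i$ and on the $i$-dead patches. Let $\mathcal G_i$ be the space of such flows, with initial values in $W^\perp$ and zero final values. Let $n_i$ be the number of $i$-alive patches in $\mathcal Y$. We claim that
$$\dim\mathcal G_i\big|_{\mathcal Y}\le2wn_i-L+C\varepsilon L+r.\tag{S3}$$

To prove this, cut the edges $\mathcal D_i$ and put identity maps in the $i$-dead patches. Close the outer ends of $\mathcal D_i$, the final boundary and the initial boundary with Lagrangian subspaces. Choose the initial one inside $W^\perp$. By fact (i), the flows of this network define a Lagrangian subspace
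$$\Lambda\subset V_{\mathcal D}\oplus V_{\rm alive}.$$
The two summands describe the inner ends of $\mathcal D_i$ and the $2wn_i$ legs of the $i$-alive patches. A subspace of $\mathcal G_i$ of codimension at most $r$ restricts into $\Lambda\cap V_{\rm alive}$. Equality of the two entanglement entropies of $\Lambda$ gives
$$\dim(\Lambda\cap V_{\rm alive})=2wn_i-(n_{\rm in}+n_{\rm out})+\dim(\Lambda\cap V_{\mathcal D}).\tag{S4}$$

An element of $\Lambda\cap V_{\mathcal D}$ comes from a flow that vanishes on all $i$-alive patches. No $i$-alive box contains a cut edge, because $i$-alive and $i$-dead boxes never touch. In each $i$-alive box $Q\in\mathcal B$ the flow therefore belongs to $N_Q$. It vanishes on the $i$-alive boundary of $\Sigma_i$, except on exceptional edges.

Inside $\Sigma_i$, the flow is determined by its incoming values and by one coefficient per measurement. There are fewer than $\varepsilon L$ measurements, since all of them lie in $\mathcal C_i$. With (S1),
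$$\dim(\Lambda\cap V_{\mathcal D})\le2n_{\rm in}+C\varepsilon L .$$
Together with (S2) and (S4), this proves (S3).

An element of $\mathcal G_i$ that vanishes on all of $\mathcal Y$ also vanishes on $\partial\Sigma$, except on exceptional edges. Recording the values on $\partial\Sigma$ therefore adds at most $C\varepsilon L$ dimensions to (S3). The number of candidates for the whole tuple is at most
$$q^{\,2w\sum_in_i\,-\,kL\,+\,kr\,+\,C\varepsilon L}.\tag{S5}$$

On a faithful patch $Y$ in a box $Q$, the tuple spans $d_Y=k-\dim K(Q)$ dimensions. By Witt's theorem, a uniform Clifford satisfies the prescribed input–output relations with probability at most
$$\prod_{j=0}^{d_Y-1}\big(q^{2w-j}-q^j\big)^{-1}\le Cq^{-2wd_Y}.$$
Since $\sum_Yd_Y=\sum_in_i$, the product over $\mathcal Y$ cancels the first term in the exponent of (S5), up to a factor $C^{|\mathcal Y|}\le e^{C\varepsilon L}$.

Summing over the fixed data and adding the events discarded in Sec. S3, the total probability is at most
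$$CL^C\,q^{kr-kL}\,e^{C\varepsilon L}.$$
The constant in the last exponent depends only on $q$. Choosing $\varepsilon$ so that $C\varepsilon\le\ln q$ gives $CL^Cq^{5r-4L}$, which proves Proposition 3. ∎
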